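\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\def\Q{{\bf Q}}
\def\Z{{\bf Z}}
\def\R{{\bf R}}
\def\T{{\bf T}}
\def\Qb{\overline{\bf Q}}
\def\End{\mathop{\rm End}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\dv{\mathop{\rm div}\nolimits}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Points on modular curves and algebraic subgroups of their Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

A point $x$ on a curve $X$ of genus $g\geq 2$ can be regarded as an element of the Jacobian $J$, and one can ask how much of $J$ it generates. The natural measure is
$$r(x)=\mbox{the dimension of the smallest algebraic subgroup of $J$ containing $x$}.$$
Thus $r(x)=0$ means that $x$ is a torsion point. For a curve over $\Qb$, Raynaud \cite{Ra} proved that this happens for only finitely many $x$. The Zilber--Pink conjecture predicts finiteness for the much larger set where $r(x)\leq g-2$, and this was proved by Habegger and Pila \cite{HP}, using a height bound of R\'emond \cite{Re}.

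Neither theorem says which points are in the finite set. For torsion points on the modular curves $X_0(N)$, with $N\geq 23$ prime and the cusp $\infty$ as origin, the answer was conjectured by Coleman, Kaskel and Ribet \cite{CKR} and proved by Baker \cite{Ba} and Tamagawa \cite{Ta}: once $N>71$, the only torsion points are the two cusps. Ribet and Kim \cite{RK} gave a short proof by Galois theory. In our notation, the result is that $r(x)\geq 1$ for every other point.

The genus of $X_0(N)$ is about $N/12$. We will show that the cusps remain the only solutions when the torsion subgroup is replaced by the union of all algebraic subgroups of dimension less than $N^{1-\epsilon}$.

\begin{thm}
Let $N\geq 23$ be prime and let $x\in X_0(N)(\Qb)$ be a point other than a cusp.

{\rm (i)} For every $\epsilon>0$ there is an $N_0(\epsilon)$, independent of $x$, such that
$$r(x)\geq N^{1-\epsilon}\qquad\mbox{if } N>N_0(\epsilon).$$

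{\rm (ii)} If $x$ is not a CM point, then $r(x)\geq cN/(\log N)^4$, where $c>0$ is an effective absolute constant.
\end{thm}

Nothing is assumed about the degree or the height of $x$. The exponent of $N$ is best possible, since $r(x)\leq g$. We have not been able to prove that $r(x)$ is always a positive proportion of $g$. The proportion could not exceed one half, because the fixed points of the Atkin--Lehner involution $w$ lie in the plus part of $J_0(N)$ up to torsion. The constant $N_0(\epsilon)$ is ineffective, as it comes from Siegel's bound for class numbers.

For Heegner points, the Gross--Zagier formula \cite{GZ} turns (i) into a nonvanishing theorem that is uniform in the discriminant. Namely, if $N>N_0(\epsilon)$ splits in an imaginary quadratic field $K$ of odd discriminant, then at least $N^{1-\epsilon}$ newforms $f$ of weight 2 and level $N$ have $L'(f/K,\chi,1)\neq 0$ for some class group character $\chi$.

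The method also says something about subgroups of any codimension.

\begin{thm}
Let $A$ be a quotient of $J_0(N)$ of dimension $a\geq 1$. Let $x$ be a non-cuspidal point of degree $d$ over $\Q$ whose image in $A$ is torsion. Then the Weil height of $j(x)$ satisfies
$$h(j(x))\ll \frac Na\Big(1+\frac{\sqrt N}{d}\Big)(\log N)^8 .$$
Consequently, every non-cuspidal point of degree $d$ with non-integral $j$-invariant has
$r(x)\geq g-O\big((d+\sqrt N)(\log N)^8\big)$.
The constants are absolute and effective.
\end{thm}

The idea is to follow how the N\'eron--Tate height of $x$ is shared among the Hecke eigenspaces. The share of a newform $f$ is the expected fraction $1/g$, corrected by local terms and by the pairing of $x$ with a fixed vector $c_f\in J_0(N)(\Q)\otimes\R$. The local terms can make a share appreciably smaller, but not appreciably larger. The vectors $c_f$ are combinations of Heegner divisors, so the theorem of Gross, Kohnen and Zagier controls all of the pairings at once. The estimate that results is just strong enough to be combined with the isogeny theorem of Gaudron and R\'emond.

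The closest earlier work on heights is that of Michel and Ullmo \cite{MU} on small points of $X_0(N)$, and that of Parent \cite{Pa}, who bounds heights of quadratic points through the winding quotient. Several ingredients are borrowed. Lemma 2 is an explicit case of Mumford's inequality \cite{Mu}, and estimating Green functions by heat kernels follows Jorgenson and Kramer \cite{JK2}. The $c_f$ are Chow--Heegner points in the sense of \cite{DRS}; their expression by Heegner divisors and their role in height identities are used by Dogra and Le Fourn \cite{DL}. Playing a height estimate against the isogeny theorem is the strategy of Bilu and Parent \cite{BP}.

\section{Heights on $X_0(N)$}

Write $X=X_0(N)$, $J=J_0(N)$, $\mu=N+1$ and $L=\log N$. Implied constants, and constants called $C$, are absolute and effective unless an $\epsilon$ appears. The value of $\epsilon$ may change from line to line.

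A divisor $D$ is identified with the class of $D-(\deg D)\infty$ in $J(\Qb)\otimes\R$. Both cusps become zero there, by the Manin--Drinfeld theorem. Let $\ip{\ }{\ }$ be the N\'eron--Tate pairing attached to $2\Theta$, and $\|\ \|$ its norm. Let $h(x)$ be the Weil height of $j(x)$, which is zero at the cusps, and put
$$H(x)=h(x)+L,\qquad \ell_v(x)=\log^+|j(x)|_v .$$
Sums $\sum_v$ run over the places of a sufficiently large number field, and are always weighted by local degree over global degree. Thus $\sum_v\ell_v(x)=h(x)$ for non-cuspidal $x$.

At each place $v$ we work on the complex or Berkovich analytification of $X$. Let $\rho_v$ be $\mu^{-1}$ times the pull-back by $j$ of the Haar probability measure on the unit circle, or of the point mass at the Gauss point. Let $G_v(x,x')$ be the symmetric Green function for $\rho_v$. It has singularity $-\log|z(x)-z(x')|_v$ on the diagonal, where $z$ is a local coordinate, and it has mean zero for $\rho_v$. We extend it linearly to divisors. Comparison with the Green function of the $j$-line gives
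\begin{equation}\label{push}
\begin{split}
G_v(x,j^*t)&=-\log|j(x)-t|_v+\ell_v(x)+\log^+|t|_v,\\
G_v(x,j^*\infty)&=\ell_v(x).
\end{split}
\end{equation}
Metrize the cotangent line at $x$ by
$\|dz\|_v=\lim_{x'\to x}|z(x')-z(x)|_v\,e^{G_v(x,x')}$.

\begin{lem}
For $x\neq x'$, and for any nonzero cotangent vector $\xi$ at $x$ defined over $\Qb$,
\begin{align}
\ip{x}{x'}&=-\sum_vG_v(x,x')+\frac{h(x)+h(x')}{\mu},\label{glob}\\
\|x\|^2&=-\sum_v\log\|\xi\|_v+\frac{2h(x)}{\mu}.\label{adj}
\end{align}
\end{lem}

{\em Proof.} By N\'eron's decomposition of the height pairing, $\ip{\ }{\ }+\sum_vG_v$ vanishes on disjoint divisors of degree zero. So it has the form $\sigma(x)+\sigma(x')$. Summing $x'$ over fibres of $j$ and using (\ref{push}) gives $\sigma=h/\mu$. For (\ref{adj}), write $\xi=d\phi$ for a rational function $\phi$ vanishing at $x$. Then $-\log|\phi|_v=G_v(\cdot,\dv\phi)+b_v$ for constants $b_v$. The product formula and (\ref{glob}) give $\sum_vb_v=-h(\dv\phi)/\mu$, where $h$ is extended linearly. Now apply (\ref{glob}) to $x$ and $\dv\phi-x$. $\square$

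\medskip
We need to know $G_v$ at three kinds of places.

\smallskip
(a) If $v$ is finite and prime to $N$, then $G_v$ is the intersection pairing on the smooth model. In particular, $G_v\geq 0$.

\smallskip
(b) Suppose $v\mid N$. The skeleton of the Deligne--Rapoport model \cite{DR} has two vertices, one for each cusp, and they support $\rho_v$. Each supersingular curve gives an edge between them of length $kL$, where $2k$ is the number of its automorphisms. At most two edges have $k>1$, and $\sum 1/k=(N-1)/12$. Let $s=s_v(x)\in[0,1]$ be the relative position of the retraction of $x$, with $s=0$ at the vertex of $\infty$.

The function $G_v$ is the sum of the Green function of the graph and an intersection term $i_v\geq0$ (see \cite{Zh}). The latter vanishes unless the two points lie in the same disc off the skeleton. The resistance between the vertices is $12L/(N-1)$. Hence
\begin{equation}\label{graph}
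G_v(x,x')=i_v(x,x')+\gamma(x,x')+O(L/N),
\end{equation}
where $\gamma=kL\min(s,s')(1-\max(s,s'))$ for two points on the same edge, and $\gamma=0$ otherwise. Indeed, the error is affine along each edge in each variable, and at the vertices it is bounded by the resistance.

\smallskip
(c) Suppose $v\mid\infty$. Let $Y(x)$ be the largest imaginary part in the $SL_2(\Z)$-orbit of a point $\tau$ representing $x$. Then $\ell_v=2\pi Y+O(1)$. Let $K_t$ be the hyperbolic heat kernel for $\Gamma_0(N)$, and let $V=\pi\mu/3$ be the area. The hyperbolic Green function is $G_{\rm hyp}=2\pi\int_0^\infty(K_t-V^{-1})\,dt$. Both $\rho_v$ and the hyperbolic measure come from the $j$-line, so
$$G_v(x,x')=G_{\rm hyp}(x,x')+\frac{\beta(x)+\beta(x')}{\mu},$$
where $\beta=\log(({\rm Im}\,\tau)^6|\Delta(\tau)|)+\ell_v+{\rm const}=O(\log 2Y)$. Selberg's bound $3/16$ for the spectral gap gives
\begin{equation}\label{gap}
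|K_t(x,x')-V^{-1}|\leq e^{-3(t-1)/16}\sqrt{K_1(x,x)K_1(x',x')}\qquad(t\geq1).
\end{equation}
Comparison with level one gives $K_1(x,x)\ll Y(x)$. Therefore
\begin{equation}\label{heat}
G_v(x,x')=2\pi\int_0^TK_t(x,x')\,dt+O(T/N),\qquad T=10\log(2NY(x)Y(x')).
\end{equation}
The same formula holds for $G_{\rm hyp}$.

For the cusps we use $u=\Delta(N\tau)/\Delta(\tau)$. Its divisor is $(N-1)(\infty-0)$, and its norm to the $j$-line is $\pm N^{-12N}$. With (\ref{push}), this gives
\begin{equation}\label{cusp}
\begin{split}
G_v(x,\infty)&=\frac{\ell_v(x)}{\mu}-\frac{N}{N^2-1}\Big(\log|u(x)|+\frac{12NL}{\mu}\Big),\\
G_v(x,0)&=\frac{\ell_v(x)-G_v(x,\infty)}{N}.
\end{split}
\end{equation}
Since $-CNY\leq\log|u|\leq CY$, both are at least $-C(Y+L)/N$. If $x$ has a $\Gamma_0(N)$-representative with ${\rm Im}\,\tau\geq 2$, then $Y(x)\ll 1+\max(G_v(x,\infty),0)$.

\begin{lem}
For distinct non-cuspidal points, $\ip{x}{x'}\leq C(H(x)+H(x'))/N$.
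\end{lem}

{\em Proof.} Insert (a), (\ref{graph}) and (\ref{heat}) in (\ref{glob}), and discard the nonnegative terms. $\square$

\medskip
Next we bound $\|x\|$ from below. Let $e=e_2+e_3$, where $e_i$ is the sum of the elliptic points of order $i$ on $X$. Put $\theta(x)=\sum s_v(1-s_v)$, the weighted sum being over the places $v\mid N$ at which $x$ retracts to an edge with $k>1$.

\begin{lem}
Let $N$ be large, and let $x$ be a point of degree $d$ that is neither cuspidal nor elliptic. Then
$$H(x)\ll\|x\|^2+|\ip{x}{e}|+L\theta(x),\qquad
L\theta(x)^2\ll\frac{\|x\|^2+L}{d}+\frac{H(x)}{N}.$$
\end{lem}

{\em Proof.} We apply (\ref{adj}) to a sixth root of
$$\eta=\frac{(dj)^6}{j^4(j-1728)^3}=\Delta\cdot\Big(\frac{dq}{q}\Big)^6,\qquad
\dv\eta=j^*\infty-6(\infty+0)-3e_2-4e_3 .$$
Put $a_v=-\frac16\log\|\eta\|_v(x)$. Let $S_v=\sum_P\max(G_v(x,P),0)$, where $P$ runs over the cusps and the elliptic points. The lower bounds above and (\ref{glob}) show that
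$$\sum_vS_v\leq|\ip{x}{e}|+O(H(x)/N).$$

At a place of type (a), the $q$-expansion shows that $\dv\eta$ has no vertical component. Hence $a_v\geq\ell_v/6-S_v$.

At a place of type (b), the expansions at the two cusps show that $\eta$ has absolute value $1$ at the vertex of $\infty$ and $N^{-6}$ at the other vertex. Elliptic points have ordinary reduction. So on a supersingular annulus with coordinate $z$, the function $\eta/(dz/z)^6$ is invertible, and the logarithm of its absolute value is affine in $s$. By (\ref{graph}),
$$a_v\geq\ell_v/6-S_v+\big(s-ks(1-s)\big)L-O(L/N).$$

At a place of type (c), let $\varrho=\lim_{x'\to x}(G_v(x,x')+\log{\rm dist}(x,x'))$. Then $a_v=\ell_v/6-\log Y-\varrho+O(1)$. By (\ref{gap}) and (\ref{heat}),
$$\varrho\leq C\Big(1+\frac YN+K_1(x,x)+\sum_{\delta\neq\pm1}\int_0^1k_t(\tau,\delta\tau)\,dt\Big),$$
where $k_t$ is the heat kernel of the half-plane and $\delta$ runs over $\Gamma_0(N)$. If $Y\leq2$, this is bounded except for the rotations about a nearby elliptic point $P$. They contribute $O(\log^+(1/{\rm dist}(x,P)))$, which is $O(1+S_v)$ by (\ref{heat}). If $Y>2$, it is bounded except for the translations. They contribute $O(Y/N)$ near the cusp $0$, and $O(Y)=O(1+S_v)$ near $\infty$. So in all cases $\varrho\leq C(1+Y/N+S_v)$.

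Adding up, we find
$$\|x\|^2\geq\frac{h(x)}6+L\sum_{v\mid N}\big(s_v-k_vs_v(1-s_v)\big)
-C\Big(|\ip{x}{e}|+\frac{H(x)}N+\log(h(x)+2)\Big).$$
The involution $w$ preserves $e$ and the pairing, and replaces $s$ by $1-s$. Add the inequalities for $x$ and $wx$. Since $1-2s(1-s)\geq1/2$, the middle terms total at least $L/2-4L\theta(x)$. This gives the first assertion.

For the second, let $x_1,\dots,x_d$ be the conjugates of $x$. On a common edge we have $\gamma\geq Ls(1-s)s'(1-s')$. Retaining these terms in the proof of Lemma 2 gives
$$0\leq\Big\|\sum x_i\Big\|^2\leq d\|x\|^2-L\big(d^2\theta(x)^2/2-d\big)+Cd^2H(x)/N .\qquad\square$$

\medskip
We now separate the eigenspaces. Let $\T$ be the Hecke algebra. Its real characters correspond to the $g$ normalized newforms $f=\sum a_n(f)q^n$, and every vector has an orthogonal decomposition $z=\sum_fz_f$. For $t\in\T\otimes\Q$, the quadratic form $\ip{z}{tz}$ is the canonical height of a symmetric $\Q$-line bundle on $J$. Its restriction to $X$ has degree $2\tr t$, the trace being taken on cusp forms. Let $c_t\in J(\Q)\otimes\R$ be the class of this restriction. The map $t\mapsto c_t$ is linear, so it extends to $\T\otimes\R$. We write $c_f$ for its value on the projector onto the $f$-eigenspace.

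Petersson norms will never be divided by the area. By \cite{HL} and its appendix,
\begin{equation}\label{HL}
\|f\|^2\gg N/L .
\end{equation}

\begin{lem}
Let $t\in\T\otimes\Q$ be an idempotent of trace $a$. For non-cuspidal $x$,
$$\ip{x}{tx}=\frac{2a}{\mu}h(x)-\ip{x}{c_t}+R,$$
where $-C\Lambda\leq R\leq C\dfrac aN\Lambda$ and $\Lambda=L^5+\log(h(x)+2)$.
\end{lem}

{\em Proof.} The line bundle is the pull-back of an ample class on a quotient of $J$. So the curvature $m_v$ of its canonical metric, restricted to $X$, is a positive measure of mass $2a$. It is dominated by the measure for $t=1$. Put $U_v(x)=\int G_v(x,\cdot)\,dm_v$.

The canonical local height for a divisor $Z$ representing the bundle differs by a constant from $G_v(\cdot,Z)-U_v$. Sum over $v$, use (\ref{glob}), and determine the constant by evaluating at $\infty$. This gives the stated formula with
$$R=\sum_v\big(U_v(\infty)-U_v(x)\big).$$

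At places of type (a), $m_v=2a\rho_v$ and $U_v=0$.

At places of type (b), the measure for $t=1$ is $2g$ times the canonical probability measure of the skeleton, and gives each edge mass at most $2$ (\cite{Zh}, \cite{Gu}). So (\ref{graph}) gives $U_v(\infty)=O(aL/N)$ and $-CaL/N\leq U_v(x)\leq CL$.

At places of type (c), $m_v$ is twice the sum of the measures $|f|^2dx\,dy/\|f\|^2$ over the $a$ forms selected by $t$. Parseval's formula at the two cusps, Deligne's bound and (\ref{HL}) give
$$\int Y\,dm_v\ll a\Big(1+L\sum_n\frac{\sigma_0(n)^2}{n}e^{-n/N}\Big)\ll aL^5 .$$
Since $m_v$ is $w$-invariant and $u\circ w=N^{-12}/u$, we have $\int\log|u|\,dm_v=-12aL$. So (\ref{cusp}) gives $U_v(\infty)=O(aL^5/N)$. Also (\ref{heat}) gives $U_v(x)\geq-Ca(L^5+\log 2Y(x))/N$.

Finally, $m_v$ has bounded density with respect to hyperbolic area \cite{JK1}. The function $G_{\rm hyp}(x,\cdot)$ has mean zero and is at least $-CT/N$, so its $L^1$-norm is $O(\log 2NY(x))$. Hence $U_v(x)\leq C\log2NY(x)$. Summing over $v$ proves the lemma. $\square$

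\section{Background on Heegner divisors and isogenies}

Here we collect the deeper results that the proof uses. For $m>0$, put
$$Z_m=\sum_Q\frac{1}{|\Gamma_Q|}[z_Q]\in J(\Q)\otimes\R .$$
The sum is over the $\Gamma_0(N)$-classes of positive definite integral forms $Q=[A,B,C]$ of discriminant $-m$ with $N\mid A$. The point $z_Q$ is the root of $Q$, and $\Gamma_Q$ is its stabilizer in $\Gamma_0(N)/\pm1$. In terms of moduli, a form $Q$ gives a pair $(E,\mathcal C)$, with $\mathcal C$ of order $N$, and an endomorphism of the pair with square $-m$. We have $e=3Z_3+2Z_4$.

\medskip
(0) By Ribet \cite{Ri}, $\End(J_{\Qb})\otimes\Q=\T\otimes\Q$. So the abelian subvarieties of $J$ correspond to the idempotents of $\T\otimes\Q$. In particular, there is an idempotent $t$ of trace $r(x)$ with $tx=x$.

\medskip
(1) For $n$ prime to $N$, and for $n<N/4$ respectively,
$$c_{T_n}=-\sum_{b^2<4n}Z_{4n-b^2},\qquad c_{wT_n}=-Z_{4Nn}.$$
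This is the classical description of the fixed points of Hecke correspondences (compare \cite{DL}). Indeed, modulo cusps, the line bundle attached to such a correspondence is minus its intersection with the diagonal. The isolated fixed points come from elliptic matrices of determinant $n$ and trace $b$. For $wT_n$ the determinant is $Nn$ and the trace is divisible by $N$, hence zero. When $n$ is a square, the orbifold self-intersection of the diagonal also occurs, but it is a multiple of the Hodge class and so is cuspidal.

\medskip
(2) The series $\sum_mZ_mq^m$ is a cusp form of weight $3/2$ in Kohnen's plus space of level $4N$. This is the theorem of Gross, Kohnen and Zagier \cite{GKZ}, extended to all $m$ by Borcherds \cite{Bo}; see \cite{EZ}, \S5, for the passage from Jacobi forms. It respects Hecke operators: for $k$ prime to $N$,
$$T_kZ_m=\sum_{b\mid k^2}\varepsilon_m(b)Z_{mk^2/b^2},\qquad|\varepsilon_m(b)|\leq\sqrt b,$$
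with the same coefficients as for the Hecke operators on the plus space.

\medskip
(3) The plus space has an orthonormal basis of real eigenforms $\Phi_f$ indexed by the newforms \cite{Ko1}. Thus
$$\sum_mZ_mq^m=\sum_fP_f\,\Phi_f,$$
with $P_f$ in the $f$-eigenspace of $J(\Q)\otimes\R$. If $wf=-f$, then $P_f=0$. If $wf=f$, then
$$\|P_f\|^2=C_0L'(f,1)$$
for an absolute constant $C_0>0$. This is \cite{GKZ}, Theorem C. In the present normalization it follows on dividing the Gross--Zagier formula by Kohnen's formula \cite{Ko2} for the squares of the coefficients of $\Phi_f$. For these $f$, the functional equation gives
$$L'(f,1)=2\sum_n\frac{a_n(f)}{n}E_1(2\pi n/\sqrt N),\qquad E_1(y)=\int_y^\infty e^{-t}\frac{dt}{t}.$$

\medskip
(4) Gaudron and R\'emond (\cite{GR}, Th\'eor\`eme 1.4) prove that two geometrically isogenous elliptic curves over a field of degree $d$ are linked by an isogeny of degree $\ll d^2(\max(h_F,1)+\log d)^2$. Here $h_F$ is the stable Faltings height of either curve. If $x=(E,\mathcal C)$ is not a CM point, the least degree of an isogeny $E\to E/\mathcal C$ is $N$. So a non-CM point of degree $d$ satisfies
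$$dH(x)\gg\sqrt N .$$
We also use the fact that an isogeny of degree at most $N^2$ changes $H$ by a bounded factor. This follows from Faltings' bound for the variation of $h_F$.

\medskip
(5) Let $x=(E,\mathcal C)$ be a CM point, and let $-D$ be the discriminant of $\End(E,\mathcal C)$. Siegel's theorem gives $d\gg D^{1/2-\epsilon}$ and $h(x)\ll D^\epsilon$. We call $x$ a {\em small Heegner point} if $D<N$. In that case $N$ splits in the CM field, so $x$ is ordinary above $N$. Write $D=D_0k_0^2$ with $-D_0$ fundamental. The conjugates of $x$ are all the Heegner points of discriminant $-D$. By (2) and M\"obius inversion, their sum is a combination of the vectors $T_kZ_{D_0}$, $k\mid k_0$, with coefficients $O(N^\epsilon)$.

\medskip
(6) Suppose $E$ has CM by the maximal order $\mathcal O$ of discriminant $-D_0$, and has supersingular reduction above $l$. Let $\pi$ be a uniformizer of $\mathcal O\otimes\Z_l$, and $\mathcal R$ the endomorphism ring of the reduction. By Gross \cite{Gr}, the endomorphisms that lift modulo $\pi^n$ are those lying $l$-adically in $\mathcal O+\pi^{n-1}\mathcal R$. Consequently, if a nonzero $\mathcal O$-antilinear endomorphism $\psi$ lifts modulo $\pi^n$ with $n\geq1$, then $n\ll{\rm ord}_l(D_0\deg\psi)$.

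\section{The dimension of the subgroup generated by a point}

Everything now depends on a mean square estimate for the numbers $\ip{x}{c_f}$. For a non-cuspidal point of degree $d$, put
$$B(x)=\frac{L^\kappa\|x\|^2}{\min(d,N)}+\frac{H(x)}{\sqrt N},$$
where $\kappa=3$ if $x$ is not a CM point and $\kappa=7$ if it is.

\begin{thm}
For every non-cuspidal $x$,
$$\ip{x}{Z_3}^2+\ip{x}{Z_4}^2\ll B(x),\qquad
\sum_f\ip{x}{c_f}^2\ll\frac{L}{\sqrt N}B(x).$$
If $x$ is a small Heegner point, then also
$$\sum_f\ip{x}{c_f}^2\ll N^{\epsilon-1}(\|x\|^2+1).$$
\end{thm}

We first deduce the two theorems of the introduction.

\medskip
{\em Proof of Theorem 1.} We may assume that $N$ is large. For (ii), this uses the theorem of Baker and Tamagawa, since the non-cuspidal torsion points are fixed by $w$ and hence are CM points.

Put $M=L^4$ for a non-CM point and $M=N^\epsilon$ for a CM point. We claim that
\begin{equation}\label{claim}
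h(x)+L^5\ll M\|x\|^2,\qquad\sum_f\ip{x}{c_f}^2\ll\frac MN\|x\|^4 .
\end{equation}
There are three cases.

If $x$ is not a CM point, then $1/\min(d,N)\ll H(x)/\sqrt N$ by fact (4). Theorem 3 and the second part of Lemma 3 show that $|\ip{x}{e}|$ and $L\theta(x)$ are $O(N^{-1/5}(\|x\|^2+H(x)))$. So the first part of Lemma 3 gives $H(x)\ll\|x\|^2$. Hence $B(x)\ll L^3\|x\|^4/\sqrt N$, and (\ref{claim}) follows.

If $x$ is a CM point with $D\geq N$, then $d\gg N^{1/2-\epsilon}$. The same argument applies with a loss of $N^\epsilon$.

If $x$ is a small Heegner point, then $H(x)\ll N^\epsilon$. By the last part of Theorem 3, it is enough to show that $\|x\|\gg L^{-3}$. Suppose first that $x$ is not elliptic. Since $\theta(x)=0$, Lemma 3 and Theorem 3 give $H(x)\ll\|x\|^2+L^4\|x\|$, which suffices. If $x$ is elliptic, then $T_2x$ equals $3x'$ or $x+2x'$, where $x'$ is a Heegner point of discriminant $-12$ or $-16$. Since $T_2$ has norm at most $2\sqrt2$, we get $\|x\|\gg\|x'\|$. This proves the claim.

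Now take $t$ as in fact (0), with trace $a=r(x)$. Then $c_t$ is the sum of $a$ of the vectors $c_f$. By Lemma 4, the Cauchy--Schwarz inequality and (\ref{claim}),
$$\|x\|^2=\ip{x}{tx}\ll\Big(\frac{aM}{N}+\sqrt{\frac{aM}{N}}\Big)\|x\|^2 .$$
Since $\|x\|>0$, we conclude that $a\gg N/M$. $\square$

\medskip
{\em Proof of Theorem 2.} Write $h=h(x)$. We may assume that $h\geq L^7$. By fact (1), $c_1=-2Z_3-Z_4$. So Lemma 4 with $t=1$ and Theorem 3 give $\|x\|^2\ll h$. Now let $t$ be the idempotent belonging to $A$, so that $tx=0$. The lower bound for $R$ in Lemma 4 gives
$$\frac{ah}{N}\ll L^5+\log(h+2)+\Big(\frac{ah}{N}L^8\Big(1+\frac{\sqrt N}{d}\Big)\Big)^{1/2}.$$
This implies the bound for $h$.

Suppose $j(x)$ is not integral at some place of $\Q(x)$. By Tate's uniformization, the valuations of $j(x)$ and $j(wx)$ there are negative integers, one of which is $N$ times the other. So $H(x)\gg N/d$. Comparing the two bounds gives $a\ll(d+\sqrt N)L^8$. If $r(x)<g$, we apply this with $a=g-r(x)$. $\square$

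\medskip
It remains to prove Theorem 3. We will average $x$ over its conjugates, so we must know how many of them can be Hecke translates of $x$. The following count uses the action of Galois on isogeny trees, as in Elkies \cite{El}.

\begin{lem}
Let $\nu(n)$ be the number of points of the divisor $(1+w)T_nx$, counted with multiplicity, that are conjugate to $x$. Then $\sum_{n<N}\nu(n)/n\ll L^{\kappa-1}$.
\end{lem}

{\em Proof.} Let $x=(E,\mathcal C)$. Cyclic subgroups of $E$ of order $l^i$ correspond to the vertices at distance $i$ from $E$ in the Bruhat--Tits tree at $l$.

Suppose $E$ has no CM. The subgroup of ${\rm Gal}(\Qb/\Q)$ that preserves its isogeny class acts on each tree by isometries, with finite orbits. The orbit of $E$ has a centre, which is a vertex or the midpoint of an edge, and all points of the orbit are equally far from it. So a path of length $i$ from $E$ to a conjugate has its first $\lceil i/2\rceil$ steps prescribed. There are therefore at most $l^{\lfloor i/2\rfloor}$ such paths.

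Suppose $E$ has CM. The vertices with the same local endomorphism ring as $E$ are those at a fixed distance from a certain vertex, edge or line. A path between two of them goes towards this set, possibly runs along it, and then goes equally far away. So there are at most $3l^{\lfloor i/2\rfloor}$ such paths.

Dividing by $\mathcal C$ does not change the position in any tree with $l\neq N$. Write the order of a cyclic subgroup as $n_0b^2$, with $n_0$ squarefree. The cyclic subgroups of this order then produce at most $2b$ conjugates in the first case, and at most $2\cdot3^{\omega(n_0b)}b$ in the second, where $\omega$ counts prime factors. An arbitrary isogeny is an integer multiple of a cyclic one. Summing over this integer, $n_0$ and $b$ gives $O(L^2)$ and $O(L^6)$ respectively. $\square$

\medskip
{\em Proof of the first two estimates of Theorem 3.} Put
$$\Phi=\sum_m\ip{x}{Z_m}q^m=\sum_f\ip{x}{P_f}\Phi_f .$$
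Let $\bar x$ be the average of the conjugates of $x$. Since $P_f$ is rational, $\ip{x}{P_f}=\ip{\bar x_f}{P_f}$. By fact (3),
$$\|\Phi\|^2\ll\sum_{wf=f}L'(f,1)\|\bar x_f\|^2
=\sum_n\frac{E_1(2\pi n/\sqrt N)}{n}\ip{(1+w)T_n\bar x}{\bar x}.$$
The terms with $n\geq N$ contribute $O(\|x\|^2/N)$, by Deligne's bound. The coefficients are positive, so the one-sided bound of Lemma 2 is enough for the other terms. It gives
$$\ip{(1+w)T_n\bar x}{\bar x}\leq\frac{\nu(n)}{d}\|x\|^2+C\frac{\sigma_1(n)}{N}H(x).$$
Now $E_1(2\pi n/\sqrt N)\ll L$, and $\sum_nE_1(2\pi n/\sqrt N)\sigma_1(n)/n\ll\sqrt N$. With Lemma 5, we obtain
\begin{equation}\label{Phi}
\|\Phi\|^2\ll B(x).
\end{equation}
Parseval's formula on the region ${\rm Im}\,\tau>1$ bounds the third and fourth coefficients of $\Phi$ by $O(\|\Phi\|)$. This proves the first estimate.

Next put
$$F=\sum_f\ip{x}{c_f}f=\sum_n\ip{x}{c_{T_n}}q^n,\qquad\vartheta=\sum_{b\in\Z}q^{b^2}.$$
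By fact (1), the cusp form $F+(\Phi\vartheta)|U_4$ of weight 2 and level $4N$ has zero coefficients at all $n$ prime to $N$. It therefore comes from level 4, where there are no cusp forms of weight 2. Thus
\begin{equation}\label{F}
F=-(\Phi\vartheta)|U_4 .
\end{equation}

The operator $U_4$ has bounded norm, and $({\rm Im}\,\tau)^{1/2}|\vartheta(\tau)|^2\ll Y^{1/2}$. The cusps of $\Gamma_0(4N)$ have width at most $4N$, so every frequency $\alpha$ in a cuspidal expansion of $\Phi$ is at least $1/(16N)$. For such $\alpha$,
$$\int_1^\infty e^{-4\pi\alpha y}\,dy\ll\sqrt N\int_1^\infty e^{-4\pi\alpha y}y^{-1/2}\,dy .$$
Parseval's formula at each cusp now gives $\|F\|^2\ll\sqrt N\|\Phi\|^2$. On the other hand, by (\ref{HL}),
\begin{equation}\label{Fnorm}
\|F\|^2=\sum_f\ip{x}{c_f}^2\|f\|^2\gg\frac NL\sum_f\ip{x}{c_f}^2 .
\end{equation}
Together with (\ref{Phi}), this proves the second estimate. $\square$

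\section{Small Heegner points}

The factor $\sqrt N$ in the bound for $\|F\|^2$ comes from the cusp $0$. For most points it is offset by the size of $dH(x)$. A small Heegner point has too few conjugates for that, but we can estimate the expansion of $F$ at this cusp directly. The count below is an upper-bound version of the intersection calculations in \cite{GKZ} and \cite{KRY}.

\begin{lem}
Let $-D_0$ be a fundamental discriminant with $D_0<N$, such that $N$ splits in $\Q(\sqrt{-D_0})$. Let $m\leq N^3$ be divisible by $N$ but not by $N^2$. Then
$$|\ip{Z_{D_0}}{Z_m}|\ll N^\epsilon\big(1+\sqrt{mD_0}/N\big).$$
\end{lem}

{\em Proof.} The two divisors are disjoint. They have degrees $O(N^\epsilon\sqrt{D_0})$ and $O(N^\epsilon\sqrt m)$, and their points have height $O(N^\epsilon)$. So the terms involving $h$ in (\ref{glob}) are acceptable, as are the error terms in (\ref{graph}) and (\ref{heat}). Above $N$ nothing else remains, because the first divisor is ordinary and the second supersingular. Both divisors are rational, so we may fix one place $v$ of $\Qb$ above each of the other places of $\Q$.

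Let $(E,\mathcal C)$ be a point of $Z_{D_0}$. Write $\mathcal O=\End E$ and $\lambda=\sqrt{-D_0}$. Let $\mathcal R$ be the endomorphism ring of the reduction of $E$ if $v$ is finite, and the ring of $\Z$-linear endomorphisms of the period lattice if $v$ is infinite. The contribution of this point at $v$ is bounded by a sum over the elements $\phi\in\mathcal R$ that preserve $\mathcal C$ and satisfy $\phi^2=-m$. At a finite place, the summand is $O(-\log|I|_v)$, where $I$ is the smallest ideal modulo which $\phi$ lifts. At the infinite place it is $O(\int_0^Tk_t\,dt)$, evaluated at the fixed points of $\lambda$ and $\phi$, with $T\ll L$.

Put
$$b=\lambda\phi+\phi\lambda\in\Z,\qquad\psi=\lambda\phi-\phi\lambda .$$
The pair $(b,\psi)$ determines $\phi$. Since $N\mid m$, the map $\phi$ is zero on $\mathcal C$ and on $E[N]/\mathcal C$. So $N$ divides $b$, which is the trace of $\lambda\phi$. The element $\psi$ is $\mathcal O$-antilinear. Its norm is $4mD_0-b^2$, which is nonzero because $N$ divides $mD_0$ exactly once. In particular, finite places of ordinary reduction contribute nothing.

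The antilinear elements of $\mathcal R$ form an invertible $\mathcal O$-module. Translating $E$ by an ideal class multiplies the class of this module by the square of that class or of its inverse, and does not change the content of its norm form. Thus $\psi$ gives an integral ideal whose norm is determined by $b$ and divides $4mD_0-b^2$. This ideal determines $E$ up to the 2-torsion of the class group, and then determines $\psi$ up to units. There are two choices of $\mathcal C$. By genus theory and the divisor bound, the number of triples $(E,\mathcal C,\phi)$ with a given $b$ is therefore $O((N+|b|)^\epsilon)$.

At finite places we have $b^2<4mD_0$, which leaves $O(1+\sqrt{mD_0}/N)$ values of $b$. For each of them, fact (6) shows that the total over all finite places is $O(N^\epsilon\log(D_0(4mD_0-b^2)))=O(N^\epsilon)$.

At the infinite place, the distance $\delta$ between the two fixed points satisfies $\cosh\delta=|b|/(2\sqrt{mD_0})$. The integral $2\pi\int_0^Tk_t\,dt$ is at most $\log\coth(\delta/2)$, and it is $O(e^{-2\delta})$ once $\delta\geq10T$. The least value of $|b|$ contributes $O(N^\epsilon)$, since $b^2-4mD_0\geq1$. Comparison with an integral shows that the other multiples of $N$ contribute $O(N^\epsilon\sqrt{mD_0}/N)$. $\square$

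\medskip
{\em End of the proof of Theorem 3.} Let $x$ be a small Heegner point, with $D=D_0k_0^2$ as in fact (5). Let $n<N/4$ and $k\mid k_0$. By fact (2) and Lemma 6,
$$|\ip{T_kZ_{D_0}}{Z_{4Nn}}|\ll N^\epsilon\sum_{b\mid k^2}\sqrt b\,\Big(1+\frac kb\sqrt{D_0}\Big)\ll N^\epsilon\sqrt D .$$
Since $d\gg D^{1/2-\epsilon}$, facts (1) and (5) give
\begin{equation}\label{small}
|\ip{x}{c_{wT_n}}|\ll N^\epsilon\qquad(n<N/4).
\end{equation}

We split the integral defining $\|F\|^2$ into three parts. On the region $Y\leq L^2$, formula (\ref{F}) gives the bound $O(L\|\Phi\|^2)$, since $U_4$ changes $Y$ by a factor of at most 4. The neighbourhood $Y>L^2$ of the cusp $\infty$ has width one. So its contribution is bounded by a constant times that of the strip $1<{\rm Im}\,\tau<2$, which we have already counted. The neighbourhood $Y>L^2$ of the cusp $0$ contributes
$$\sum_n\frac{\ip{x}{c_{wT_n}}^2}{4\pi n}\,e^{-4\pi nL^2/N}.$$
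By (\ref{small}), the terms with $n<N/4$ total $O(N^\epsilon)$. By Deligne's bound and (\ref{Fnorm}), the other terms total $O(\|F\|^2/N)$. For large $N$ we therefore have
$$\|F\|^2\ll LB(x)+N^\epsilon\ll N^\epsilon(\|x\|^2+1).$$
Another application of (\ref{Fnorm}) gives the last assertion of Theorem 3. For bounded $N$ it already follows from the second estimate. This completes the proof of all three theorems. $\square$

\end{document}
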